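\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{0.5em}{}[]

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\SY}{\mathrm{S}}
\newcommand{\UN}{\mathrm{U}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
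\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\OI}{\mathbf{O}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cay}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tp}[1]{{}^{\mathrm{t}}#1}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{The Jacquet--Rallis Fundamental Lemma for Spherical Hecke Algebras:
a Short Local Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short local proof of the Jacquet--Rallis fundamental lemma for all
spherical functions, over every non-archimedean local field. One integral
operator, with kernel \(|\det(\gamma-\gamma_1)|^s\), takes the place of the
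Hitchin fibrations of \cite{WZ24} and the trace formulas of \cite{Les23}. We also
correct the description of the transfer map in \cite{WZ24}.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The fundamental lemma for spherical functions}

Jacquet and Rallis \cite{JR11} proposed to study the unitary Gan--Gross--Prasad
conjecture by comparing orbital integrals on a unitary group and on a symmetric
space. Their fundamental lemma for the unit element was proved by Yun \cite{Yu11}
in large residue characteristic. Beuzart-Plessis \cite{BP21} later found a short
proof over \(p\)-adic fields.

For arbitrary spherical functions and arbitrary rank we know of two proofs, both
global. Leslie \cite{Les23} treats \(p\)-adic fields by a comparison of trace
formulas. Wang and Zhang \cite{WZ24} treat local function fields of
characteristic \(>2n\) by a support theorem for multiplicative Hitchin
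fibrations. Bartling and Ito \cite{BI26} note that their method of close fields
can also carry the theorem from characteristic zero to positive characteristic.

In this paper we prove the theorem using Gauss integrals, the Weil representation
of \(\SL_2\), and the classical Satake isomorphism. We assume no case of the
fundamental lemma, and we need no condition on the characteristic.

\subsubsection{}
Let \(E/F\) be an unramified quadratic extension of non-archimedean local fields.
(For \(E=F\times F\) the two integrals below are the same integral.) Put
\(K=\GL_n(\cO_E)\) and
\[
 \SY_n=\{\gamma\in\GL_n(E)\mid\bar\gamma\gamma=1\},\qquad
 \UN_n=\{\gamma\in\GL_n(E)\mid\tp{\bar\gamma}\gamma=1\}.
\]
Let \(\be\) and \(\be^\vee\) be the last standard column and row vectors. We call a
matrix \(A\) \emph{regular} if \(\det(\be^\vee A^{i+j}\be)_{0\le i,j<n}\ne0\). The
strongly regular semisimple elements of \cite{WZ24} are regular. Two regular
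elements \(A\in\SY_n\) and \(A'\in\UN_n\) \emph{match} if they are conjugate under
\(\GL_{n-1}(E)\). With \(H=\GL_{n-1}(F)\), \(H'=\UN_{n-1}\) and
\(\eta(x)=(-1)^{v(x)}\), put
\[
 \OI^\eta_{A,H}(f)=\int_Hf(g^{-1}Ag)\eta(\det g)\dd g,\quad
 \OI_{A',H'}(f')=\int_{H'}f'(g^{-1}A'g)\dd g,\quad
 \Delta(A)=\eta\bigl(\det(\be^\vee A^i)_{0\le i<n}\bigr),
\]
where \(H\cap K\) and \(H'\cap K\) have volume \(1\).

\subsubsection{}
The group \(\GL_n(E)\) acts on \(\SY_n\) by \(\gamma\mapsto g\gamma\bar g^{-1}\).
Let \(\cH_0\) be the space of compactly supported \(K\)-invariant functions on
\(\SY_n\). It is a module over the spherical Hecke algebra \(\cH_E\) of
\(\GL_n(E)\). Let \(\cH_0'\) be the spherical Hecke algebra of \(\UN_n\), and let
\(\One\in\cH_0\) and \(\One'\in\cH_0'\) be the characteristic functions of
\(\SY_n\cap K\) and \(\UN_n\cap K\).

The Satake isomorphism identifies \(\cH_E\) with the symmetric Laurent polynomials
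in \(z_1,\dots,z_n\). It identifies \(\cH_0'\) with the Laurent polynomials in
\(x_1,\dots,x_r\), \(r=\lfloor n/2\rfloor\), that are invariant under permutations
and inversions. Define \(\BC\colon\cH_E\to\cH_0'\) by
\[
 \BC(\varphi)=\begin{cases}
 \varphi(-x_1,-x_1^{-1},\dots,-x_r,-x_r^{-1})&n=2r,\\
 \varphi(x_1,x_1^{-1},\dots,x_r,x_r^{-1},1)&n=2r+1.
 \end{cases}
\]
This is base change twisted by \(\eta^{n-1}\circ\det\), as in
\cite[\S3.7]{LRZ24}.

\begin{theorem}[Jacquet--Rallis fundamental lemma]\label{thm:main}
Let \(F\) be any non-archimedean local field and \(n\ge1\).
\begin{enumerate}
\item The rule \(\varphi*\One\mapsto\BC(\varphi)\) defines a linear isomorphism
\(\cH_0\to\cH_0'\), the \emph{spherical transfer}.
\item Let \(f\in\cH_0\) have spherical transfer \(f'\), and let \(A\in\SY_n\) be
regular. If \(A\) matches \(A'\in\UN_n\), then
\[
 \Delta(A)\OI^\eta_{A,H}(f)=\OI_{A',H'}(f').
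\]
If \(A\) matches no element of \(\UN_n\), then \(\OI^\eta_{A,H}(f)=0\).
\item If \(F\) is a local function field, the spherical transfer sends \(f_\lambda\)
to \((-1)^{\pair\rho\lambda}f'_\lambda\), where \(f_\lambda\) and \(f'_\lambda\)
are the Satake functions defined by intersection complexes.
\end{enumerate}
\end{theorem}

Part (1) is due to Offen \cite{Of04} in odd residue characteristic, and here it is
a by-product. Part (2) is the fundamental lemma. Part (3) translates it into the
language of \cite{WZ24}; sheaves appear only in this translation.

\subsubsection{A correction.}\label{ssub:correction}
In \cite[\S3.4]{WZ24} the transfer is described in three ways: as Offen's map, as
\(f_\lambda\mapsto f_\lambda'\), and as the map that pairs off the characteristic
functions of corresponding Cartan cosets. The last map differs from the others, and
the fundamental lemma is false for it. Indeed, let \(n=2\) and
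\(A=A'=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)\), and let
\(f,f'\) be the characteristic functions of \(K\diag(\pi,\pi^{-1})K\) in \(\SY_2\)
and \(\UN_2\). The elements of \(H=F^\times\) that contribute have valuation
\(\pm1\), while \(H'\) is contained in \(K\). So
\[
 \Delta(A)\OI^\eta_{A,H}(f)=-2,\qquad \OI_{A',H'}(f')=0.
\]
For the Satake functions \(q^{-1}(f+\One)\) and \(q^{-1}(f'+\One')\) the two sides
are \(-q^{-1}\) and \(q^{-1}\), so the sign in (3) is also needed. It is lost in
\cite[\S3.5]{WZ24}, where a sum equal to \(\pair\rho\lambda\) is evaluated as
\(\pair{2\rho}\lambda\).

The geometric argument of \cite{WZ24} is about Satake functions. The sign is
trivial for odd \(n\), and it can always be absorbed into the descent datum that
defines \(f_\lambda\). With this reading, Theorem~\ref{thm:main} contains the main
theorem of \cite{WZ24} for all spherical functions and all orbits considered there.

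\subsection{Sketch of the proof}

\subsubsection{}
On both \(\SY_n\) and \(\UN_n\) we study the operator
\[
 f\longmapsto\int|\det(\gamma-\gamma_1)|^sf(\gamma_1)\dd\gamma_1,
\]
suitably normalized and expanded as a Laurent series \(T=\sum_jT_jt^j\). Its kernel
is invariant, so \(T\) commutes with Hecke operators. In a Cayley chart, \(T\) is
built from Fourier transforms and multiplications by invariant functions, so it
preserves the equality of orbital integrals. Finally \(T\) commutes with constant
terms, so its effect on spherical functions can be computed in rank at most two. On
both sides it is multiplication by the standard gamma factor
\[
 \prod_{i=1}^n\frac{z_i-(qt)^{-1}}{1-tz_i/q}.
\]
The coefficients of this series generate the symmetric polynomials. The theorem
therefore follows from the case of the unit.

\subsubsection{}
The closest earlier work is that of Mao and Wan. Building on Jacquet \cite{Ja04},
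they use Fourier transforms and gamma factors to pass from the unit to all
spherical functions in the Jacquet--Ye comparison \cite{MW26a}. Our last step, in
\S\ref{sub:end}, is the same as theirs. In \cite{MW26b} they treat the
Friedberg--Jacquet comparison with a family of operators acting by gamma factors.
Both papers concern Kloosterman-type integrals. What we add is an operator that
plays this role for Jacquet--Rallis integrals, and a treatment by formal series
that needs no analytic continuation. On \(\UN_n\) its kernel is familiar from the
doubling method of Piatetski-Shapiro and Rallis; see \cite{LR05}, and \cite{JLZ20}
for the symplectic analogue.

\subsubsection{}
The results of \S\ref{sec:linear} are known in characteristic zero. The
compatibility of matching with Fourier transforms, and the induction proving it,
are due to W.~Zhang \cite[Theorem~4.17]{Zha14}; we replace his local trace formula
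by a Gauss integral. The argument for the unit is that of Beuzart-Plessis
\cite{BP21}. The functional equation for the determinant is a special case of
\cite{GJ72} and \cite{Hi98}. We prove all three in arbitrary characteristic.

\subsection{Structure of the paper}

In \S\ref{sec:inv} we set up orbits and Cayley transforms, treating both sides at
once. In \S\ref{sec:linear} we carry out the Fourier analysis on Lie algebras. In
\S\ref{sec:mult} we construct \(T\) and prove its three properties. Parts (1) and
(2) of Theorem~\ref{thm:main} are proved in \S\ref{sec:proof}, and part (3) in
Appendix~\ref{sec:satake}.

\subsection{Notations}

\begin{itemize}
\item \(\cO\), \(\pi\), \(q\): the valuation ring of \(F\), a uniformizer, and the
size of the residue field;
\item \(v\): the valuation of \(E\), with \(|x|=q^{-v(x)}\), so that the module of
\(E\) is \(|\cdot|^2\); we put \(\eta(0)=0\);
\item \(\theta\): a generator of \(\cO_E\) over \(\cO\), so that
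\(\theta-\bar\theta\) is a unit; \(E^1\): the elements of norm \(1\);
\item \(\psi\): an additive character of \(F\) with conductor \(\cO\);
\item \(\cS(Z)\): the locally constant compactly supported functions on \(Z\), with
values in \(\bbC\cong\overline{\mathbb Q}_\ell\);
\item \(\mu^*=(-\mu_n,\dots,-\mu_1)\) for \(\mu\in\bbZ^n\); \(\le\): the dominance
order; \(\rho\): half the sum of the positive roots;
\item \(\Lambda\): the dominant \(\lambda\in\bbZ^n\) with \(\lambda=\lambda^*\). We
put \(\lambda^+=(\lambda_1,\dots,\lambda_r,0,\dots,0)\) and
\(|\lambda^+|=\sum_{i\le r}\lambda_i\).
\end{itemize}

\section{Relative Invariant Theory}\label{sec:inv}

\subsection{The setup}

\subsubsection{}
A \emph{triple} is \(\bx=(X,w)\), where \(X\in\Mat_n(E)\) and \(w=(u,u^\vee)\)
consists of a column and a row. We write \(X[w]=u^\vee Xu\). The group \(\GL_n(E)\)
acts by \(g\bx=(gXg^{-1},gu,u^\vee g^{-1})\). A triple is \emph{regular} if the
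Hankel matrix \((X^{i+j}[w])_{0\le i,j<n}\) is invertible, that is, if \(u\) and
\(u^\vee\) are both cyclic for \(X\). Two regular triples \emph{match} if they are
conjugate under \(\GL_n(E)\).

\subsubsection{}
A \emph{side} is one of the following sets of data, where \(h\) is an invertible
Hermitian matrix.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|cccccc}
 &X^\dagger&W&G&\epsilon&\kappa&\omega(X,w)\\\hline
 \text{symmetric}&\bar X&\{w=\bar w\}&\GL_n(F)&1&1&
 \eta(\det(u^\vee X^i)_{0\le i<n})\\
 \text{unitary}&h^{-1}\,\tp{\bar X}h&\{u^\vee=\tp{\bar u}h\}&\UN(h)&-1&
 \eta(\det h)&1
\end{array}
\]
We identify the sides given by isometric forms. For \(n\ge1\) there are then two
unitary sides, distinguished by \(\kappa\), and for \(n=0\) there is one. The one
with \(h=1\) is called \emph{standard}. On each side put
\[
 J=\{X\in\Mat_n(E)\mid X^\dagger=X\},\qquad
 Y=\{\gamma\in\Mat_n(E)\mid\gamma^\dagger\gamma=1\}.
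\]
Thus \(Y=\SY_n\) on the symmetric side, and \(Y=\UN_n\) on the standard unitary
side.

An \(\cO_E\)-lattice \(L\subset E^n\) is \emph{admissible} if \(L=\bar L\) (symmetric
side), or if it is self-dual for \(h\) (unitary side). If \(\kappa=1\), the
admissible lattices form one \(G\)-orbit, and we give their stabilizers volume
\(1\). If \(\kappa=-1\), there are none, and we fix any Haar measure on \(G\).

\subsection{Matching orbits}

For \(\phi\) in \(\cS(J\times W)\) or \(\cS(Y\times W)\), and a regular triple
\(\bx\) in the same space, put
\[
 \OI(\bx,\phi)=\int_G(\omega\phi)(g^{-1}\bx)\dd g.
\]
The integrand has compact support: the matrices with columns \(g^{-1}X^iu\) and with
rows \(u^\vee X^ig\) bound \(g^{-1}\) and \(g\).

\begin{definition}
A \emph{family} \(\phi\) consists of one such function on each side. It
\emph{matches} if \(\OI(\bx,\phi)=\OI(\bx',\phi)\) whenever \(\bx\) on the symmetric
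side matches \(\bx'\) on a unitary side.
\end{definition}

Let \(\chi(\bx)\in\cA=\mathbb A^{2n}\) consist of the coefficients of the
characteristic polynomial of \(X\) and the numbers \(X^i[w]\), \(0\le i<n\). By
Cayley--Hamilton, the Hankel determinant is a polynomial in \(\chi(\bx)\). Let
\(\cA^{\mathrm{reg}}\) be the locus where it is non-zero.

\begin{lemma}\label{lem:orbits}
Every point of \(\cA^{\mathrm{reg}}(F)\) is the image of exactly one \(G\)-orbit in
\(J\times W\) on the symmetric side, and of exactly one orbit on exactly one unitary
side. These orbits match, and their orbital integrals are locally constant on
\(\cA^{\mathrm{reg}}(F)\). For suitable Haar measures on the spaces \(J\times W\),
a family \(\phi\) on them matches if and only if the measure
\(\chi_*(\omega\phi\dd\bx)\) of the symmetric side is the sum of those of the
unitary sides.
\end{lemma}

\begin{proof}
In the basis \(u,Xu,\dots,X^{n-1}u\), the matrix \(X\) is a companion matrix and
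\(u^\vee=(X^i[w])_i\). So \(\bx\mapsto((u,\dots,X^{n-1}u),\chi(\bx))\) is an
equivariant isomorphism from the variety of regular triples onto
\(\GL_n\times\cA^{\mathrm{reg}}\). On each side, the regular part of \(J\times W\)
is an \(F\)-form of this variety, and so is a \(G\)-torsor over
\(\cA^{\mathrm{reg}}\). On \(F\)-points it is therefore a locally trivial bundle over
an open subset. The companion triple lies on the symmetric side, and also on the
unitary side whose \(h\) is the Hankel matrix. No other unitary side occurs,
because the Hankel matrix is the Gram matrix of the basis \(X^iu\).

The standard volume form on triples is invariant. It is thus the product of an
invariant form on \(\GL_n\) and a nowhere vanishing form \(\Omega\) on
\(\cA^{\mathrm{reg}}\). Integration along the fibers gives
\(\chi_*(\omega\phi\dd\bx)=c\,\OI(\cdot,\phi)|\Omega|\), where \(c>0\) depends only
on the side. Rescale \(\mathrm d\bx\) so that \(c=1\).
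\end{proof}

\subsection{Lowering the rank}\label{sub:descent}

Let \(n\ge1\), \(\beta\in F^\times\) and \(w_\beta=(\be,\beta\be^\vee)\). We mark
objects of rank \(n-1\) by \(\flat\). The unitary sides on which \(u^\vee u=\beta\)
has a solution are given by \(h=\beta\diag(h^\flat,1)\), where \(h^\flat\) runs over
the unitary sides of rank \(n-1\). On these sides and on the symmetric side, \(G\)
acts transitively on \(\{w\in W\mid u^\vee u=\beta\}\), and \(w_\beta\) has
stabilizer \(G^\flat\). Write
\begin{equation}\label{eq:blocks}
 X=\begin{pmatrix}B&b\\c&y\end{pmatrix},\qquad w^\flat=(b,c).
\end{equation}
This identifies \(J\) with \(J^\flat\times W^\flat\times F\). The triple
\((X,w_\beta)\) is regular if and only if \((B,w^\flat)\) is. Two such triples match
if and only if they have the same \(y\) and the smaller triples match. On the
symmetric side, row operations give
\(\omega(X,w_\beta)=\eta(\beta)^n\omega(B,w^\flat)\).

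\subsection{The Cayley transform}\label{sub:cayley}

Put \(J^\circ=\{X\in J\mid\det(X-\theta)\ne0\}\) and \(m(X)=v(\det(X-\theta))\). For
\(\xi\in E^1\), put \(Y_\xi=\{\gamma\in Y\mid\det(\gamma-\xi)\ne0\}\). The map
\[
 \cay_\xi(X)=\xi(X-\bar\theta)(X-\theta)^{-1}
 =\xi+\xi(\theta-\bar\theta)(X-\theta)^{-1}
\]
is a \(G\)-equivariant isomorphism \(J^\circ\to Y_\xi\). It preserves regularity and
matching of triples. Since the \(Y_\xi\) cover \(Y\), every regular triple in
\(Y\times W\) on the symmetric side matches one on some unitary side. The second
expression for \(\cay_\xi\) gives
\begin{gather}
 m(X)=-v(\det(\cay_\xi X-\xi)),\label{eq:m}\\
 \cay_\xi X-\cay_\xi X_1
 =\xi(\theta-\bar\theta)(X-\theta)^{-1}(X_1-X)(X_1-\theta)^{-1}.\label{eq:diff}
\end{gather}
The polynomials \((x-\bar\theta)^i(x-\theta)^{n-1-i}\), \(0\le i<n\), form an
\(\cO_E\)-basis of the polynomials of degree \(<n\). Hence, on the symmetric side,
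\begin{equation}\label{eq:sign}
 \omega(\cay_\xi X,w)=(-1)^{(n-1)m(X)}\omega(X,w).
\end{equation}

\section{Linear Formulations}\label{sec:linear}

\subsection{Fourier transforms}

We give \(J\) and \(W\) the pairings \(\psi(\Tr XX_1)\) and
\(\psi(u^\vee u_1+u_1^\vee u)\), and the self-dual measures. A hat denotes the
Fourier transform.

\begin{lemma}\label{lem:gauss}
Let \(B\in J\) be invertible and \(\phi\in\cS(W)\). Then
\begin{equation}\label{eq:gauss}
 \kappa\int_W\hat\phi(w)\psi(B[w])\dd w
 =(\epsilon q)^{v(\det B)}\int_W\phi(w)\psi(-B^{-1}[w])\dd w.
\end{equation}
If \(X\in J\) commutes with \(B\), then also
\begin{equation}\label{eq:gauss2}
 \kappa\int_W\hat\phi(w)\omega(X,w)\psi(B[w])\dd w
 =(-q)^{v(\det B)}\int_W\phi(w)\omega(X,w)\psi(-B^{-1}[w])\dd w.
\end{equation}
\end{lemma}

\begin{proof}
On the symmetric side, \(\omega\) does not involve \(u\), and Fourier inversion gives
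\[
 \int\hat\phi(u,u^\vee)\psi(u^\vee Bu)\dd u
 =\int\phi(u,-u^\vee B)\psi(u^\vee u)\dd u.
\]
Now substitute \(u^\vee\mapsto-u^\vee B^{-1}\). This multiplies the measure by
\(q^{v(\det B)}\), and \(\omega\) by \(\eta(\det B)\).

On a unitary side the two formulas coincide. Insert the definition of \(\hat\phi\)
and complete the square. It remains to show that the integral of \(\psi(B[w])\) over
a large lattice is \(\kappa(-q)^{v(\det B)}\). We have
\(\mathrm dw=|\det h|\dd u\), where \(\cO_E^n\) has volume \(1\) for \(\mathrm du\).
After diagonalizing the Hermitian matrix \(hB\), we need to see that the integral of
\(\psi(ax\bar x)\) over a large ball in \(E\) is \((-q)^{v(a)}\). By scaling, assume
\(v(a)\in\{0,-1\}\). The norm maps \(\cO_E^\times\) onto \(\cO^\times\), so the
shells outside \(\cO_E\) contribute \(0\). The integral over \(\cO_E\) is \(1\) if
\(v(a)=0\), and \(q^{-2}(1-(q+1))=-q^{-1}\) if \(v(a)=-1\).
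\end{proof}

On \(\cS(J\times W)\), let \(\cF_W\) be \(\kappa\) times the Fourier transform in
\(w\). Let \(\cF_J\) be \(\kappa^{n-1}\) times the Fourier transform in \(X\).

\begin{proposition}\label{prop:fourier}
If a family \(\phi\) on \(J\times W\) matches, then so do \(\cF_W\phi\) and
\(\cF_J\phi\).
\end{proposition}

\begin{proof}
For \(\cF_W\) we use Lemma~\ref{lem:orbits}. A finite measure on \(F^{2n}\) is
determined by its integrals against a dense set of characters. A character pulls
back under \(\chi\) to \(\ell(X)\psi(p(X)[w])\), where \(\ell\) is a function of the
characteristic polynomial and \(p\) is a polynomial over \(F\) of degree \(<n\). We
may assume \(p\ne0\), so that \(p(X)\) is invertible for almost all \(X\). By
\eqref{eq:gauss2}, for each \(j\) we have
\[
 \int_{v(\det p(X))=j}\omega\,\cF_W\phi\cdot\ell(X)\psi(p(X)[w])\dd\bx
 =(-q)^j\int_{v(\det p(X))=j}\omega\,\phi\cdot\ell(X)\psi(-p(X)^{-1}[w])\dd\bx.
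\]
By Cayley--Hamilton, the right side is the integral of \(\omega\phi\) against a
bounded function of \(\chi(\bx)\), and this function is the same on all sides. Apply
the hypothesis and sum over \(j\).

For \(\cF_J\) we use induction on \(n\), the case \(n=0\) being trivial. By local
constancy it is enough to consider triples with \(u^\vee u=\beta\ne0\), so we are in
the situation of \S\ref{sub:descent}. Let \(Z\subset W\) be the projection of the
support of \(\phi\). The elements \(g\) with \(g^{-1}w_\beta\in Z\) form a compact
subset of \(G^\flat\backslash G\). Choose \(\alpha\in\cS(G)\) with
\(\int_{G^\flat}\alpha(g_1g)\dd g_1=1\) for all such \(g\), and put
\[
 \phi^\beta(X)=\int_G\alpha(g)s(g)\phi\bigl(g^{-1}(X,w_\beta)\bigr)\dd g.
\]
Here \(s(g)=\eta(\beta^n\det g)\) on the symmetric side, and \(s=1\) otherwise. Then
\(\phi^\beta\in\cS(J)\), and unfolding gives
\[
 \OI\bigl((X,w_\beta),\phi\bigr)
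 =\OI\bigl((B,w^\flat),\phi^\beta(\cdot,\cdot,y)\bigr).
\]
The same \(\alpha\) serves for \(\cF_J\phi\), and \((\cF_J\phi)^\beta\) is
\(\kappa^{n-1}\) times the Fourier transform of \(\phi^\beta\). We have
\[
 \Tr XX_1=\Tr BB_1+(cb_1+c_1b)+yy_1,
\]
and \(\kappa^{n-1}=(\kappa^\flat)^{n-1}\) because \(n(n-1)\) is even. So
\((\cF_J\phi)^\beta\) is obtained from \(\phi^\beta\) by applying
\(\cF_{J^\flat}\), \(\cF_{W^\flat}\) and the Fourier transform in \(y\). Each of
these preserves the property of matching for all \(y\).
\end{proof}

\subsection{The unit element}

The \emph{unit family}, on \(J\times W\) or on \(Y\times W\), is the characteristic
function of the integral triples on the symmetric and standard unitary sides, and
zero on the remaining side. Its orbital integral at \((X,w)\) is
\begin{equation}\label{eq:lattices}
 \sum_L(-\epsilon)^{\operatorname{length}(L^\vee/u^\vee\cO_E[X])}.
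\end{equation}
Here \(L^\vee=\Hom(L,\cO_E)\), the length is over \(\cO_E\), and \(L\) runs over the
admissible lattices with \(XL\subset L\), \(u\in L\) and \(u^\vee\in L^\vee\).

\begin{proposition}\label{prop:unitLie}
The unit family on \(J\times W\) matches.
\end{proposition}

\begin{proof}
We follow \cite{BP21} and use induction on \(n\). Let \(D\) be the difference of the
two orbital integrals, as a function on \(\cA^{\mathrm{reg}}(F)\), and let
\(\beta=u^\vee u\). If \(\beta\notin\cO\), both sums \eqref{eq:lattices} are empty.
If \(\beta\) is a unit, take \(w=w_\beta\). Each lattice in the sum has the form
\(L^\flat\oplus\cO_E\be\). So the sum is \(\One_\cO(y)\) times the sum for
\((B,w^\flat)\), and \(D=0\) by induction. Thus \(D\) is supported where
\(\beta\in\pi\cO\).

The quadratic space \((W,u^\vee u)\) is a sum of hyperbolic planes, or of multiples
of the norm form of \(E\). By \eqref{eq:gauss} its Weil index is \(\kappa\). So
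\(\cS(W)\) carries the Weil representation of \(\SL_2(F)\), in which
\(n(a)=\bigl(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\bigr)\) multiplies by
\(\psi(a\beta)\) and \(\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)\)
acts by \(\cF_W\) \cite[Proposition~1.3]{JL70}. By Proposition~\ref{prop:fourier},
the matching families form a subrepresentation of the space of all families. In the
quotient, the unit family is fixed by \(\cF_W\) and by \(n(\pi^{-1}\cO)\). These
elements generate \(\SL_2(F)\). Hence \(\psi(a\beta)D=D\) for all \(a\in F\). So
\(D=0\) where \(\beta\ne0\), and everywhere by local constancy.
\end{proof}

\subsection{A functional equation}

\subsubsection{}
From now on all functions are zero on the side with \(\kappa=-1\), and \(J\), \(Y\)
refer to the symmetric or the standard unitary side. We use formal series in \(t\),
possibly infinite in both directions. They are integrated coefficient by
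coefficient, with the convention \(t^{v(0)}=0\), and they can be multiplied by
Laurent polynomials. Put
\[
 \varsigma=\epsilon^{n-1},\qquad \check t=\frac{\varsigma q^n}{t},\qquad
 P_n(t)=\prod_{i=0}^{n-1}\Bigl(1-\frac{t}{q(\epsilon q)^i}\Bigr),\qquad
 Q_n(t)=\prod_{i=0}^{n-1}\Bigl(1-\frac{(\epsilon q)^i}{t}\Bigr).
\]

\begin{lemma}\label{lem:FE}
For \(\phi\in\cS(J)\) we have
\[
 P_n(t)\int_J\hat\phi(X)\,t^{v(\det X)}\dd X
 =Q_n(t)\int_J\phi(X)\,\check t^{\,v(\det X)}\dd X.
\]
\end{lemma}

\begin{proof}
Let \(n=1\). We have \(t^{v(x)}=(1-t^{-1})\sum_jt^j\One_{\pi^j\cO}(x)\). The Fourier
transform of this series is \((1-t^{-1})\Sigma\), where
\(\Sigma=\sum_j(q/t)^j\One_{\pi^j\cO}\). Since also
\((q/t)^{v(x)}=(1-t/q)\Sigma(x)\), the formula holds.

For \(n>1\), write \(X=(B,w,y)\) as in \eqref{eq:blocks}, with \(w=(b,c)\). Almost
everywhere,
\[
 \det X=y\det(B-bc/y)=\det B\cdot(y-B^{-1}[w]).
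\]
Put \(\Xi(B,y)=\iint\phi(B,w,y_1)\psi\bigl(y(y_1-B^{-1}[w])\bigr)\dd w\dd y_1\). This
function is bounded, and it vanishes for \(B\) outside a compact set. With a second
variable \(s\) and \(s_1=(\epsilon q)^{1-n}s\), define
\begin{align*}
 Z_1&=\int\hat\phi(X)\,t^{v(\det(B-bc/y))}s^{v(y)}\dd X,\\
 Z_2&=\iint\Xi(B,y)\,\check t^{\,v(\det B)}s_1^{v(y)}\dd B\dd y,\\
 Z_3&=\int\phi(X)\,\check t^{\,v(\det B)}(q/s_1)^{v(y-B^{-1}[w])}\dd X.
\end{align*}
Every coefficient is an absolutely convergent integral.

Fix \(y\ne0\). The function \(B\mapsto\int\hat\phi(B+bc/y,w,y)\dd w\) lies in
\(\cS(J^\flat)\). By \eqref{eq:gauss} applied to \(B/y\), its inverse Fourier
transform at an invertible \(B\) is
\((\epsilon q)^{v(\det B)-(n-1)v(y)}\Xi(B,y)\). So the induction hypothesis gives
\(P_{n-1}(t)Z_1=Q_{n-1}(t)Z_2\).

Next fix an invertible \(B\). Then \(\Xi(B,\cdot)\) is the Fourier transform of
\(y\mapsto\int\phi(B,w,y+B^{-1}[w])\dd w\), which lies in \(\cS(F)\). So the case
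\(n=1\) gives \((1-s_1/q)Z_2=(1-s_1^{-1})Z_3\). Together,
\[
 (1-s_1/q)P_{n-1}(t)Z_1=(1-s_1^{-1})Q_{n-1}(t)Z_3.
\]
In \(Z_1\) and in \(Z_3\), the coefficients of a given total degree are absolutely
summable, since \(\hat\phi\) and \(\phi\) are integrable. We may therefore put
\(s=t\). Then \(q/s_1=\check t\), and the lemma follows.
\end{proof}

\subsubsection{}\label{ssub:Pi}
The set \(\{v(\det X)=j\}\) is open and closed in \(J\). So we can define
\[
 \Pi_j=\cF_J^{-1}\circ\One_{\{v(\det X)=j\}}\circ\cF_J,\qquad
 \Pi=\sum_j\Pi_jt^j\colon\cS(J)\longrightarrow\cS(J)(\!(t)\!).
\]
Since \(\cF_J^{-1}=\cF_J^3\), Proposition~\ref{prop:fourier} shows that each
\(\Pi_j\), acting on the variable \(X\), preserves matching families.
Lemma~\ref{lem:FE}, applied to the translate \(\phi(X+\cdot)\), says that
\begin{equation}\label{eq:riesz}
 P_n(t)\,\Pi\phi(X)=Q_n(t)\int_J\check t^{\,v(\det(X-X_1))}\phi(X_1)\dd X_1.
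\end{equation}

\section{Multiplicative Formulations}\label{sec:mult}

\subsection{Spherical functions}

\subsubsection{}\label{ssub:pairs}
For a function \(f\) on \(Y\) or \(J\), we write \(\OI(\bx,f)\) for
\(\OI(\bx,f\otimes\One_{W(\cO)})\), where \(W(\cO)\) is the set of integral points.
We say that \((f,f')\) is a \emph{matching pair} if the family
\((f\otimes\One_{W(\cO)},f'\otimes\One_{W(\cO)},0)\) matches.

An admissible lattice with \(\be\in L\) and \(\be^\vee\in L^\vee\) has the form
\(L^\flat\oplus\cO_E\be\). So for \(f\in\cH_0\) and \(f'\in\cH_0'\),
\[
 \OI\bigl((A,\be,\be^\vee),f\bigr)=\Delta(A)\OI^\eta_{A,H}(f),\qquad
 \OI\bigl((A',\be,\be^\vee),f'\bigr)=\OI_{A',H'}(f').
\]
By \S\S\ref{sub:descent}--\ref{sub:cayley}, the triple \((A,\be,\be^\vee)\) matches
either some \((A',\be,\be^\vee)\) with \(A'\in\UN_n\), or a triple on the side with
\(\kappa=-1\). Hence both assertions of Theorem~\ref{thm:main}(2) hold for every
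matching pair of spherical functions.

\subsubsection{}
We recall the Cartan decompositions. There is a basis of \(\cO_E^n\) in which the
standard Hermitian form is given by the antidiagonal permutation matrix \(w_0\). In
this basis, the elements \(\gamma_\lambda=\pi^\lambda\), \(\lambda\in\Lambda\),
represent the double cosets of \(\UN_n\cap K\) in \(\UN_n\).

On the symmetric side, let \(\gamma_\lambda\in\SY_n\) be block diagonal with blocks
\[
 g_0\diag(\pi^{\lambda_i},\pi^{-\lambda_i})g_0^{-1}\quad(1\le i\le r),\qquad
 g_0=\begin{pmatrix}1&1\\\theta&\bar\theta\end{pmatrix},
\]
followed by \(1\) if \(n\) is odd. It lies in
\(\Car^\lambda=\SY_n\cap K\pi^\lambda K\). On both sides, \(\gamma_\lambda\) has
eigenvalues \(\pi^{\lambda_1},\dots,\pi^{\lambda_n}\).

\begin{lemma}[cf.\ \cite{Of04}]\label{lem:cartan}
The \(K\)-orbits on \(\SY_n\) are the sets \(\Car^\lambda\), \(\lambda\in\Lambda\).
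\end{lemma}

\begin{proof}
By Hilbert 90, the map \(g\bar g^{-1}\mapsto L=g^{-1}\cO_E^n\) identifies the
\(K\)-orbits with the \(\GL_n(F)\)-orbits of lattices. The relative position
\(\lambda\) of \(L\) and \(\bar L\) satisfies \(\lambda=\lambda^*\), and it
determines the module \(N=L/(L\cap\bar L)\) up to isomorphism. Write
\(L\cap\bar L=L_0\otimes\cO_E\) and \(L+\bar L=L_1\otimes\cO_E\). Then
\((L_1/L_0)\otimes\cO_E=N\oplus\bar N\). Let \(L'\) be a second lattice with the same
\(\lambda\). An isomorphism \(N\cong N'\) and its conjugate descend to an isomorphism
\(L_1/L_0\cong L_1'/L_0'\). This lifts to an isomorphism \(L_1\cong L_1'\) of free
\(\cO\)-modules of rank \(n\), which carries \(L\) to \(L'\).
\end{proof}

\subsection{Some simple cases}

\begin{lemma}\label{lem:unit}
\((\One,\One')\) is a matching pair.
\end{lemma}

\begin{proof}
This is a reduction to the Lie algebra, as in \cite[\S2.6]{Yu11}. Consider two
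matching triples, and write \((\gamma,w)\) for either. Both sums \eqref{eq:lattices}
are empty unless the characteristic polynomial is integral. In that case the ring
\(R=\cO_E[\gamma]\) contains \(\gamma^\dagger=\gamma^{-1}\), and \((R,\dagger)\) is
the same for both triples. A non-trivial \(\dagger\)-fixed idempotent of \(R\)
splits the triples into matching triples of smaller rank, and it factors
\eqref{eq:lattices} accordingly. So we may assume that \(\dagger\) permutes the
maximal ideals of \(R\) transitively.

If \(\gamma-1\) is not a unit, then \((\pi,\gamma-1)\) is a \(\dagger\)-stable
maximal ideal, hence the only one. As \(E^1\) has \(q+1\) residue classes, there is
in all cases some \(\xi\in E^1\) with \(\gamma-\xi\in R^\times\). Then
\(X=\cay_\xi^{-1}(\gamma)\) satisfies \(\cO_E[X]=R\). So the sums
\eqref{eq:lattices} for \((\gamma,w)\) and \((X,w)\) agree, and
Proposition~\ref{prop:unitLie} applies.
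\end{proof}

For \(n=2\) one can compute everything, as in \cite[\S7]{LRZ24}. For \(j\ge0\), let
\(f_j\in\cH_0\) and \(f_j'\in\cH_0'\) be \(q^{-j}\) times the characteristic function
of \(Y\cap\pi^{-j}\Mat_2(\cO_E)\). These functions form bases.

\begin{lemma}\label{lem:rank2}
Let \(n=2\), and let \(f\mapsto f'\) be the linear map with
\(f_j\mapsto(-1)^jf_j'\).
\begin{enumerate}
\item It sends \(\varphi*\One\) to \(\BC(\varphi)\) for all \(\varphi\in\cH_E\).
\item Given \(f'\), the function \(f\) is the unique element of \(\cH_0\) with
\(\Delta(A)\OI^\eta_{A,H}(f)=\OI_{A',H'}(f')\) for all matching \(A\) and \(A'\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The tree of \(\PGL_2(E)\) has valency \(q^2+1\). It contains the tree of
\(\PGL_2(F)\), which has valency \(q+1\). In the lattice picture, \(q^jf_j\) is the
characteristic function of the vertices at distance \(\le j\) from this subtree.
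The element \(q(z_1+z_2)\) acts as the adjacency operator, and \(z_1z_2\) acts
trivially. Counting neighbors gives \((z_1+z_2)*f_j=f_{j+1}+f_{j-1}\), with
\(f_{-1}=f_0\). The Satake transform of \(f'_j\) is \(\sum_{|i|\le j}x^i\). So
\((x+x^{-1})f'_j=f'_{j+1}+f'_{j-1}\), with \(f'_{-1}=-f'_0\). This proves (1).

(2) Write \(A=\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)\). The
unitary matrix \(A'\) has the same \(a\), \(d\) and \(bc\). Hence \(v(a)=v(d)\), and
\(v(bc)=v(1-d\bar d)\) is even. If \(v(d)<-j\), the integrals of \(f_j\) and \(f'_j\)
vanish. Otherwise \(v(bc)\ge-2j\), and
\[
 \OI_{A',H'}(f'_j)=q^{-j},\qquad
 \Delta(A)\OI^\eta_{A,H}(f_j)=q^{-j}\sum_{i=-j}^{v(bc)+j}(-1)^i=(-q)^{-j}.
\]
This proves the identity. The values \(d=0,\pi^{-1},\pi^{-2},\dots\) all occur, which
proves uniqueness.
\end{proof}

\subsection{The operator \texorpdfstring{\(T\)}{T}}

\subsubsection{}
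A top-degree form with coefficients in \(E\) on a smooth \(F\)-variety defines a
measure, by taking \(|\cdot|\) in local coordinates. Give \(Y\) the measure defined by
\(\bigwedge_{i,j}\mathrm d\gamma_{ij}\). For \(f\in\cS(Y)\), define the formal series
\[
 If(\gamma)=\int_Y\check t^{\,v(\det(\gamma-\gamma_1))}f(\gamma_1)\dd\gamma_1.
\]
The measure and the kernel are invariant under \(\GL_n(E)\) on the symmetric side,
and under \(\UN_n\times\UN_n\) on the unitary side. So \(I\) commutes with these
groups.

For a function \(f\) on \(Y\) and \(X\in J^\circ\), put
\[
 f^\xi(X)=(\varsigma q^n)^{m(X)}f(\cay_\xi X).
\]
If \(f\in\cS(Y_\xi)\), then \(f^\xi\in\cS(J^\circ)\subset\cS(J)\). By
\eqref{eq:diff}, in the chart \(\cay_\xi\) we have
\[
 \mathrm d\gamma=q^{2nm(X)}\dd X,\qquad
 v(\det(\gamma-\gamma_1))=v(\det(X-X_1))-m(X)-m(X_1).
\]
So for \(f\in\cS(Y_\xi)\), formula \eqref{eq:riesz} gives
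\begin{equation}\label{eq:I}
 Q_n(t)(If)^\xi=P_n(t)\,t^m\,\Pi(t^mf^\xi)\qquad\text{on }J^\circ.
\end{equation}

\subsubsection{}\label{ssub:partition}
A general \(f\) can be cut into such pieces. Take distinct
\(\xi_0,\dots,\xi_n\in E^1\). Let \(Y_{(i)}\) be the set of \(\gamma\) for which
\(i\) is the least index maximizing \(|\det(\gamma-\xi_i)|\). The maximum is never
zero. So \(Y_{(i)}\) is open and closed in \(Y\) and is contained in \(Y_{\xi_i}\). It
is defined by a condition on the characteristic polynomial. We put
\(f_{(i)}=f\One_{Y_{(i)}}\in\cS(Y_{\xi_i})\).

Given \(\gamma\), we may choose the \(\xi_i\) different from its eigenvalues. Then
\eqref{eq:I} shows that \(Q_n(t)If(\gamma)\) lies in the field \(\bbC(\!(t)\!)\).

\begin{definition}
For \(f\in\cS(Y)\) and \(\gamma\in Y\), we put
\[
 Tf(\gamma)=\sum_jT_jf(\gamma)\,t^j=P_n(t)^{-1}\bigl(Q_n(t)If(\gamma)\bigr)
 \in\bbC(\!(t)\!).
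\]
\end{definition}

The operator \(T\) commutes with the same groups as \(I\), and
\begin{equation}\label{eq:chart}
 (Tf)^\xi=t^m\,\Pi(t^mf^\xi)\qquad\text{for }f\in\cS(Y_\xi).
\end{equation}

\begin{proposition}\label{prop:T}
The operator \(T\) maps \(\cH_0\) to \(\cH_0(\!(t)\!)\) and \(\cH_0'\) to
\(\cH_0'(\!(t)\!)\). It is linear over \(\cH_E\) and \(\cH_0'\) respectively. If
\((f,f')\in\cH_0\times\cH_0'\) is a matching pair, then so is \((T_jf,T_jf')\) for
every \(j\).
\end{proposition}

\begin{proof}
Let \(f\) be spherical, on either side. By equivariance, \(Tf\) is constant on Cartan
cosets, and \(T\) commutes with Hecke operators, which are finite sums of
translations. To bound the support, take all \(\xi_i\ne1\). By \eqref{eq:chart} and
\eqref{eq:m}, the order in \(t\) of \(Tf_{(i)}(\gamma_\lambda)\) is at least
\[
 -v(\det(\gamma_\lambda-\xi_i))-C\ \ge\ |\lambda^+|-n\,v(1-\xi_i)-C,
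\]
with \(C\) independent of \(\lambda\). So each \(T_jf\) has compact support, and
\(T_jf=0\) for \(j\ll0\).

By \eqref{eq:sign} and the definition of \(\varsigma\), the identity
\begin{equation}\label{eq:OIcayley}
 \OI\bigl((X,w),f^\xi\bigr)
 =\bigl((-1)^{n-1}q^n\bigr)^{m(X)}\,\OI\bigl((\cay_\xi X,w),f\bigr)
\end{equation}
holds on both sides, for any function \(f\) whose integral converges. Now let
\((f,f')\) be a matching pair. Fix two matching triples, and choose the \(\xi_i\)
different from their eigenvalues. Each \((f_{(i)},f'_{(i)})\) is a matching pair. By
\eqref{eq:OIcayley}, so is \((f_{(i)}^{\xi_i},f_{(i)}^{\prime\,\xi_i})\). In the chart
\(\cay_{\xi_i}\), the function \(m\) has one constant value \(m_i\) on our two orbits.
By \eqref{eq:chart}, \((T_jf_{(i)})^{\xi_i}\) agrees there with the finite sum
\[
 \sum_l\Pi_{j-m_i-l}\bigl(\One_{\{m=l\}}f_{(i)}^{\xi_i}\bigr),
\]
and likewise for \(f'\). These two sums form a matching pair by \S\ref{ssub:Pi}.
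Apply \eqref{eq:OIcayley} again and sum over \(i\).
\end{proof}

\subsection{Constant terms}

\subsubsection{}
Let \(\fm\) and \(\fn\) be the block diagonal and the strictly block upper triangular
matrices in \(\Mat_n(E)\), for the following block sizes \(n_l\). On the symmetric
side they are \(2,\dots,2\), followed by \(1\) if \(n\) is odd. On the unitary side
they are all \(1\), and we use the basis in which \(h=w_0\). Both \(\fm\) and \(\fn\)
are stable under \(\dagger\). The space \(Y_M=Y\cap\fm\) is \(\SY_2^r\), respectively
\((E^\times)^r\), times \(E^1=\SY_1=\UN_1\) if \(n\) is odd. For \(\gamma\in Y_M\) and
\(X\in J\cap\fm\), put
\[
 f^M(\gamma)=\int_{Y\cap(\gamma+\fn)}f,\qquad \phi^M(X)=\int_{J\cap(X+\fn)}\phi.
\]
Both measures are defined by the wedge product of the differentials of the entries
in \(\fn\).

On the unitary side, the fiber over \(\gamma=\diag(\gamma_i)\) is a coset of the
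unipotent radical of the Borel subgroup. Its measure is the normalized Haar measure
times \(\prod_{i<j}|\gamma_i|=\prod_{i<j}|\gamma_i/\gamma_j|^{1/2}\), the square root
of the modulus character. So \(f'\mapsto f'^M\) is the Satake transform. The
symmetric side behaves in the same way.

\begin{lemma}\label{lem:CT}
The map \(f\mapsto f^M\) is injective on \(\cH_0\), and \(\One^M\) is a positive
multiple of the characteristic function of \(Y_M\cap K\). Moreover
\((\varphi*f)^M=\varphi*f^M\). On the right, the Laurent polynomial \(\varphi\) is
viewed in the spherical Hecke algebra of \(M=\fm^\times\).
\end{lemma}

\begin{proof}
Let \(P=(\fm\oplus\fn)^\times\). An element \(p\in P\) with diagonal blocks \(p_l\)
permutes the fibers. It multiplies their measures by
\(\prod_{l<l'}|\det p_l|^{n_{l'}}|\det p_{l'}|^{-n_l}=\delta_P(p)^{1/2}\). Since
\(\GL_n(E)=PK\), we get \((\varphi*f)^M=\varphi_M*f^M\), where \(\varphi_M\) is the
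usual constant term. It has the same Satake transform as \(\varphi\). The function
\(\One^M\) is invariant under \(M\cap K\), and its support is the single orbit
\(Y_M\cap K\).

Let \(f\ne0\), and let \(\lambda\) be maximal with \(f(\gamma_\lambda)\ne0\). An
element \(\gamma\) of the fiber over \(\gamma_\lambda\) has eigenvalues
\(\pi^{\lambda_i}\). The eigenvalues of each \(\wedge^i\gamma\) are bounded by its
largest entry, so \(\gamma\in\Car^\nu\) for some \(\nu\ge\lambda\). Hence
\(f^M(\gamma_\lambda)\) is a positive multiple of \(f(\gamma_\lambda)\).
\end{proof}

\subsubsection{}
The factors \(\SY_2\) and \(E^1\) of \(Y_M\) already carry an operator \(T\). A factor
\(E^\times=\{\diag(a,\bar a^{-1})\}\) has the Cayley chart
\(a=\xi(x-\bar\theta)/(x-\theta)\), defined on the factor
\(E=\{\diag(x,\bar x)\}\) of \(J\cap\fm\). There
\(m(x)=v(x-\theta)+v(x-\bar\theta)\). On this factor we put
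\[
 Tf(a)=\frac{1-t^{-2}}{1-t^2/q^2}\int_{E^\times}
 (\varsigma q/t)^{2v(a-a_1)-v(aa_1)}f(a_1)\frac{\mathrm da_1}{|a_1|^2},
\]
where \(\cO_E\) has volume \(1\), \(\varsigma=(-1)^{n-1}\), and we multiply by the
numerator first. In the chart, the exponent is \(2v(x-x_1)-m(x)-m(x_1)\) and the
measure is \(q^{2m(x_1)}\dd x_1\). Apply \eqref{eq:riesz} in rank one, with
\((E,q^2,t^2)\) in place of \((F,q,t)\). It shows that \eqref{eq:chart} holds on this
factor, with \(f^\xi=(\varsigma q)^mf\circ\cay_\xi\).

Let \(T_M\) be the tensor product of the operators \(T\) on the factors of \(Y_M\).

\begin{proposition}\label{prop:CT}
For spherical \(f\) on either side, \((Tf)^M=T_M(f^M)\).
\end{proposition}

\begin{proof}
Fix \(\gamma\in Y_M\). By \S\ref{ssub:partition}, it suffices to prove the identity at
\(\gamma\) when \(f\in\cS(Y_\xi)\) and \(\gamma\in Y_\xi\). For
\(X\in J^\circ\cap\fm\) with blocks \(X_l\), let \(m_l=v(\det(X_l-\theta))\). For a
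function \(f_1\) on \(Y_M\), put
\(f_1^\xi(X)=\prod_l(\varsigma q^{n_l})^{m_l}f_1(\cay_\xi X)\). Then \(T_M\) satisfies
\eqref{eq:chart}, with \(\Pi\) replaced by its analogue \(\Pi_M\) on \(J\cap\fm\).
Indeed, this holds on each factor, since \(\varsigma=1\) whenever a factor \(\SY_2\)
or \(E^1\) is present.

The Cayley transform maps the fiber over \(X\) isomorphically onto the fiber over
\(\cay_\xi X\). By \eqref{eq:diff}, its Jacobian is \(\prod_lq^{(n-n_l)m_l}\). Hence
\((f^\xi)^M=(f^M)^\xi\), and the same holds for \(Tf\).

The annihilator of \(J\cap\fn\) in \(J\) is \(J\cap(\fm\oplus\fn)\). So
\(\phi\mapsto\phi^M\) commutes with the Fourier transform. Both \(\det\) and \(m\) are
constant on the fibers. Therefore \((\Pi\phi)^M=\Pi_M(\phi^M)\), and the proposition
follows from \eqref{eq:chart}.
\end{proof}

\section{The Proof of the Fundamental Lemma}\label{sec:proof}

\subsection{The gamma factor}

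Put
\[
 \Gamma_t(z)=\frac{z-(qt)^{-1}}{1-tz/q},\qquad
 \Gamma=\prod_{i=1}^n\Gamma_t(z_i)\in\cH_E(\!(t)\!).
\]

\begin{proposition}\label{prop:gamma}
We have \(T\One'=\BC(\Gamma)\) and \(T\One=\Gamma*\One\).
\end{proposition}

\begin{proof}
The group \(E^1\) consists of \(q+1\) residue classes, each of volume \(q^{-1}\). So
for \(n=1\), on either side,
\[
 I\One=1+(1-q^{-1})\sum_{i\ge1}t^{-i},\qquad T\One=\Gamma_t(1).
\]

Next take \(f=\One_{\cO_E^\times}\) on a factor \(E^\times\), and let \(j=v(a)\). The
integral in \(Tf(a)\) is \((1-q^{-2})(\varsigma t/q)^{|j|}\) if \(j\ne0\). It is
\(1-2q^{-2}+(1-q^{-2})\sum_{i\ge1}t^{-2i}\) if \(j=0\). In both cases
\[
 Tf(a)=t^{-2}\delta_{j,0}
 +\frac{(1-t^{-2})(1-q^{-2})}{1-t^2/q^2}\,(\varsigma t/q)^{|j|}.
\]
Multiplying by \(x^j\) and summing over \(j\), we obtain
\[
 t^{-2}+\frac{(1-t^{-2})(1-q^{-2})}{(1-\varsigma tx/q)(1-\varsigma tx^{-1}/q)}
 =\Gamma_t(\varsigma x)\,\Gamma_t(\varsigma x^{-1}).
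\]
By Proposition~\ref{prop:CT}, this proves \(T\One'=\BC(\Gamma)\) for all \(n\).

Now let \(n=2\). By Lemma~\ref{lem:unit} and Proposition~\ref{prop:T}, the
coefficients of \(T\One\) and of \(T\One'=\BC(\Gamma)\) form matching pairs.
Lemma~\ref{lem:rank2} then forces \(T\One=\Gamma*\One\). For general \(n\), the cases
\(n\le2\), Proposition~\ref{prop:CT} and Lemma~\ref{lem:CT} give
\[
 (T\One)^M=T_M(\One^M)=\Gamma*\One^M=(\Gamma*\One)^M.
\]
Since the constant term is injective, \(T\One=\Gamma*\One\).
\end{proof}

\subsection{From the unit to all spherical functions}\label{sub:end}

\subsubsection{}\label{ssub:triangular}
We first prove part (1) of Theorem~\ref{thm:main}. By Lemma~\ref{lem:CT},
\(\varphi*\One=0\) if and only if \(\varphi*\One^M=0\). By Lemma~\ref{lem:rank2}(1),
this means that \(\varphi\) vanishes on the locus where \(z_{2i-1}z_{2i}=1\) for
\(i\le r\), and \(z_n=1\) if \(n\) is odd. That is the condition \(\BC(\varphi)=0\).

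Both maps from \(\cH_E\) are surjective, by triangularity. The function
\(\One_{K\pi^{\lambda^+}K}*\One\) is supported on the \(\Car^\nu\) with
\(\nu\le\lambda\), and it is positive at
\(\pi^{\lambda^+}w_0\pi^{-\lambda^+}\in\Car^\lambda\). The image under \(\BC\) of the
Schur polynomial \(s_{\lambda^+}\) has highest term
\((-1)^{(n-1)|\lambda^+|}x_1^{\lambda_1}\cdots x_r^{\lambda_r}\). This proves (1).

\subsubsection{}
Let \(\mathcal G\) be the space of \(\varphi\in\cH_E\) for which
\((\varphi*\One,\BC(\varphi))\) is a matching pair. By \S\ref{ssub:pairs}, part (2)
follows if \(\mathcal G=\cH_E\). By Lemma~\ref{lem:unit}, \(1\in\mathcal G\). So it
suffices to show that the subalgebra
\(\mathcal R=\{\varphi\mid\varphi\mathcal G\subset\mathcal G\}\) is all of \(\cH_E\).

By Propositions~\ref{prop:T} and~\ref{prop:gamma},
\[
 T(\varphi*\One)=(\varphi\Gamma)*\One,\qquad T(\BC(\varphi))=\BC(\varphi\Gamma).
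\]
Since the \(T_j\) preserve matching pairs, \(\mathcal R\) contains the coefficients of
\(\Gamma\). It therefore contains the coefficients of
\[
 \log\bigl((-qt)^n\Gamma\bigr)=\sum_{i=1}^n\log\frac{1-qtz_i}{1-tz_i/q}
 =\sum_{j\ge1}\frac{q^{-j}-q^j}{j}\,(z_1^j+\dots+z_n^j)\,t^j.
\]
So \(\mathcal R\) contains the power sums, hence all symmetric polynomials. It also
contains \((z_1\cdots z_n)^{-1}\), which acts trivially on both sides. Thus
\(\mathcal R=\cH_E\), and part (2) of Theorem~\ref{thm:main} is proved.\qed

\appendix

\section{Supplement on Satake Functions}\label{sec:satake}

Here we prove Theorem~\ref{thm:main}(3), which involves no orbital integrals. The
sign \((-1)^{\pair\rho\lambda}\) also appears in the work of Lusztig and Yun
\cite{LY13} on involutions of the Satake category. We obtain it by comparing two
Gram matrices.

\subsection{Review of geometric Satake}

\subsubsection{}
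Let \(F=k(\!(\pi)\!)\). For dominant \(\mu\in\bbZ^n\), let \(V_\mu\) be the
irreducible representation of \(\GL_n(\bbC)\), and \(s_\mu\in\cH_E\) its character.
Let \(\IC_\mu\) be the intersection complex of the Schubert variety, equal to
\(\overline{\mathbb Q}_\ell[\pair{2\rho}\mu](\pair\rho\mu)\) on the open stratum. We
view it as a bi-invariant complex on the loop group of \(\GL_n\).

Put \(\iota(g)=g^{-1}\) and \(\tau(g)=\tp g^{-1}\). Then \(\SY_n\) and \(\UN_n\) are
the fixed points of \(\iota\circ\Fr\) and \(\tau\circ\Fr\) on the loop group. For
\(\lambda\in\Lambda\), the complex \(\IC_\lambda\) has unique \(\iota\)- and
\(\tau\)-equivariant structures that are trivial on the open stratum. The traces of
\(\iota\circ\Fr\) and \(\tau\circ\Fr\) on its stalks are the \emph{Satake functions}
\(f_\lambda\in\cH_0\) and \(f'_\lambda\in\cH_0'\). Both equal
\(q^{-\pair\rho\lambda}\) on the open stratum.

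\subsubsection{}
Let \(\mathcal U\subset\GL_n(\bbC)\) be the compact unitary group. On it the pinned
automorphism is \(\sigma(g)=\dot w_0\bar g\dot w_0^{-1}\). Here the bar is complex
conjugation, and \(\dot w_0\) is antidiagonal with alternating signs, so that
\(\dot w_0^2=(-1)^{n-1}\). We view \(\cH_0'\) as an algebra of functions on
\(\mathcal U\) invariant under \(\sigma\)-conjugation, with \(x_i=g_i/g_{n+1-i}\) on
diagonal matrices. We use the following standard facts; see \cite[\S5]{Zhu17}.
\begin{enumerate}
\item[(a)] We have
\(\IC_\mu*\IC_\nu\cong\bigoplus_\lambda\IC_\lambda\otimes\Hom(V_\lambda,V_\mu\otimes V_\nu)\),
with Frobenius acting trivially on the multiplicity spaces. The trace function of
\(\IC_\mu\) on \(\GL_n(E)\) is \((-1)^{\pair{2\rho}\mu}s_\mu\).
\item[(b)] \(\IC_\mu\) is pure of weight \(0\). Its stalks on a stratum \(\nu<\mu\)
lie in degrees less than \(-\pair{2\rho}\nu\).
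\item[(c)] The Satake transform of \(f'_\lambda\) is
\(g\mapsto\Tr(g\sigma\mid V_\lambda)\), where \(\sigma\) fixes the highest weight
vector.
\end{enumerate}

\subsection{The comparison of bases}

Fix a finite subset of \(\Lambda\) that is closed downward, and index all matrices by
it. Define matrices \(a\) and \(a'\) by
\[
 s_{\lambda^+}*\One=\sum_\nu a_{\lambda\nu}f_\nu,\qquad
 \BC(s_{\lambda^+})=\sum_\nu a'_{\lambda\nu}(-1)^{\pair\rho\nu}f'_\nu.
\]
Since \(\pair\rho\lambda\equiv(n-1)|\lambda^+|\pmod 2\), the matrix \(a'\) is
unitriangular by \S\ref{ssub:triangular}. Part (3) amounts to the equality \(a=a'\).

\begin{lemma}\label{lem:independent}
The matrix \(a\) is unitriangular. It does not change when \(k\) is replaced by a
finite extension, and \(E\) by the unramified quadratic extension of the new field
\(F\).
\end{lemma}

\begin{proof}
Put \(\mu=\lambda^+\). The stalk of \(\IC_\mu*\IC_{\mu^*}\) at \(\gamma\) is the
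cohomology of the affine Grassmannian with coefficients in
\(g\mapsto\IC_\mu(g)\otimes\IC_\mu(\gamma^{-1}g)\). The involution
\((\gamma,g)\mapsto(\gamma^{-1},\gamma^{-1}g)\) exchanges the two factors. This makes
the convolution \(\iota\)-equivariant over \(k\).

For \(\gamma\in\SY_n\), the twisted Frobenius acts on the Grassmannian by
\(g\mapsto\gamma\Fr(g)\). Its fixed points are the cosets \(gK\subset\GL_n(E)\) with
\(g^{-1}\gamma\bar g\in K\). At such a point it exchanges the two tensor factors, so
its trace is the trace of \(\Fr^2\) on one of them. By (a) and the
Grothendieck--Lefschetz formula, the convolution has trace function
\(\pm s_\mu*\One\).

Now decompose the convolution by (a). The summands with \(\nu\ne\nu^*\) are exchanged
in pairs and contribute zero. So, up to a sign independent of \(\nu\), the number
\(a_{\lambda\nu}\) is the trace of \(\iota\) on the multiplicity space of
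\(\IC_\nu\). This trace does not change under extension of \(k\). For \(\nu=\lambda\)
the multiplicity is \(1\), and \(a_{\lambda\lambda}>0\) by \S\ref{ssub:triangular}. So
\(a_{\lambda\lambda}=1\), which also fixes the sign.
\end{proof}

\subsubsection{}
Let \(N_{\lambda\nu}\) be the number of irreducible summands of
\(V_{\lambda^+}\otimes V_{\nu^+}^\vee\), counted with multiplicity. Give \(\SY_n\) the
invariant measure for which \(\Car^0\) has volume \(1\), and let \(q\to\infty\) through
the extensions of \(k\). For every dominant \(\mu\),
\[
 (s_\mu*\One)(1)=\sum_{g\in\GL_n(F)/\GL_n(\cO)}s_\mu(g)\longrightarrow1.
\]
Indeed, the number of cosets of type \(\nu\) is asymptotic to
\(q^{\pair{2\rho}\nu}\). By (a) and (b), \(s_\mu(\pi^\nu)\) equals
\(q^{-\pair{2\rho}\nu}\) for \(\nu=\mu\), and is \(o(q^{-\pair{2\rho}\nu})\) for
\(\nu<\mu\). The adjoint of \(s_\mu\) on \(L^2(\SY_n)\) is \(s_{\mu^*}\). So the Gram
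matrix of the functions \(s_{\lambda^+}*\One\) tends to \(N\).

By (b) and Lemma~\ref{lem:independent}, the matrix expressing these functions in the
orthogonal basis \(q^{-\pair\rho\nu}\One_{\Car^\nu}\) tends to \(a\). Hence
\(a^{-1}N(a^{-1})^*\) is diagonal, where \(*\) is the conjugate transpose.

\subsubsection{}
On \(\mathcal U\), the function \(\BC(s_\mu)\) is
\(g\mapsto s_\mu((-1)^{n-1}g\sigma(g))=s_\mu(g_1\bar g_1)\), where \(g_1=g\dot w_0\).
Let \(c_{ij}\) be the matrix coefficients of \(V_\mu\) in an orthonormal basis of its
real form, so that \(c_{ij}(\bar g)=\overline{c_{ij}(g)}\). Schur orthogonality gives
\[
 \int_{\mathcal U}\BC(s_\mu)=\sum_{i,j}\int_{\mathcal U}c_{ij}\overline{c_{ji}}=1.
\]
So the Gram matrix of the functions \(\BC(s_{\lambda^+})\) in \(L^2(\mathcal U)\) is
\(N\). By (c) and Schur orthogonality, the \(f'_\nu\) are orthonormal. Hence
\(N=a'a'^*\).

The unitriangular matrix \(c=a^{-1}a'\) therefore has \(cc^*\) diagonal. This forces
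\(c=1\), and part (3) of Theorem~\ref{thm:main} is proved.\qed

\end{document}
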